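# Optimal Bicriteria Approximations for $(k,\ell)$-Median under Dynamic Time Warping, and the Hardness of Piercing Boxes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, how many additional centers compensate for the failure of the triangle inequality in clustering under the $p$-dynamic time warping (DTW) distance. For input curves of complexity $m$, arbitrary $k$, and fixed dimension and center complexity $\ell$, we compute in polynomial time $O(k\log\log m)$ centers whose cost is within $1+\varepsilon$ of the optimal $(k,\ell)$-median cost. For $\ell\ge3$ the factor $\log\log m$ is necessary, even on the real line, unless NP has randomized quasi-polynomial algorithms. For $\ell\le2$, $O(k)$ centers suffice. The lower bound rests on a simulation of arbitrary bounded set systems by axis-parallel boxes, which also settles three questions in computational geometry. Under the same assumption, the known $O(\log\log n)$-approximations for hitting rectangles in the plane and for piercing boxes in $\mathbb R^3$ are optimal. Unconditionally, weak $\varepsilon$-nets for boxes in $\mathbb R^3$ can require $\Omega(\frac1\varepsilon\log\log\frac1\varepsilon)$ points, matching the known upper bound.

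## 1 Introduction

Large collections of time series are commonly summarized by a few representative curves. In the $(k,\ell)$-median problem, one is given $n$ curves with at most $m$ vertices and seeks $k$ centers with at most $\ell$ vertices that minimize the sum of distances to the input. The distance most used in practice is dynamic time warping (DTW). It is not a metric, so the constant-factor algorithms for metric $k$-median do not apply.

Conradi, Kolbe, Psarros and Rohde [CKPR24] approximated DTW by a metric and obtained an $O((m\ell)^{1/p})$-approximation in polynomial time. Their algorithms and coresets are built on $(\alpha,\beta)$-approximations, which use $\beta k$ centers and cost at most $\alpha$ times the optimum for $k$ centers. In all of their bounds, $\alpha$ is polynomial in $m$. This paper asks how large $\beta$ must be for this loss to disappear. We find the trade-off between $\alpha$ and $\beta$, up to constant factors in $\beta$.

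The answer is governed by a classical geometric problem. In the space of center curves, a DTW ball is approximately a union of constantly many axis-parallel boxes, and choosing centers amounts to piercing these boxes. Our lower bounds for boxes do not involve DTW, and Sections 4 and 5 can be read without Section 3.

**Related Work.** Computing even one optimal center of unrestricted complexity under DTW is NP-hard [BFN20, BDS20]. For fixed $\ell$ and dimension, Buchin et al. [BDGPR22] gave a $(1+\varepsilon)$-approximation for $k=1$, as well as clustering algorithms whose running time is exponential in $k$. For the discrete Fréchet distance, which satisfies the triangle inequality, near-linear time approximation schemes are known for constant $\ell$ [DHPS25, DHPSY26]. For arbitrary costs and a finite set of candidate centers, Lin and Vitter [LV92] gave a $(1+\varepsilon,O(\varepsilon^{-1}\log n))$-approximation.

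**Hitting and Piercing Boxes.** Given axis-parallel boxes, the *hitting* problem asks for the fewest points from a given set that meet all of them. The *piercing* problem allows arbitrary points. Aronov, Ezra and Sharir [AES10] constructed $\varepsilon$-nets of size $O(\frac1\varepsilon\log\log\frac1\varepsilon)$ for boxes in two and three dimensions, and derived an $O(\log\log\mathrm{OPT})$-approximation for hitting. Ezra [Ezr10] proved the same bound for weak nets in every fixed dimension, which gives the same ratio for piercing (see [AHRS24]).

Pach and Tardos [PT13] showed that the planar bound for strong nets is tight. This does not limit other algorithms, and it does not apply to weak nets. Hitting rectangles is APX-hard [CG14], and Tomon [Tom23] separated the piercing number of boxes in $\mathbb R^3$ from their packing number. To our knowledge, constant-factor approximations had not been ruled out for hitting rectangles or for piercing boxes in $\mathbb R^3$, and no superlinear lower bound was known for weak nets for boxes in any fixed dimension.

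**Results.** Fix the dimension $d$ and the parameters $\ell$, $p$ and $\varepsilon$. For every $\alpha\ge1+\varepsilon$ we give a deterministic polynomial-time $(\alpha,\beta)$-approximation with
$$\beta=O\big(\log(2+\log_\alpha m)\big),$$
and with $\beta=O(1)$ if $\ell\le2$ (Theorem 8).

For $\ell\ge3$ we prove matching lower bounds (Theorem 16). If $\beta$ is a large constant, the best achievable cost ratio is $m^{2^{-\Theta(\beta)}}$ unless $\mathrm{NP}\subseteq\mathrm{BPP}$. For every ratio between $1+\varepsilon$ and $2^{\sqrt{\log m}}$, the best achievable $\beta$ is $\Theta(\log\log m)$ unless NP has randomized quasi-polynomial algorithms.

The proof has two steps. First, a random construction turns any bounded set system into a system of points and rectangles, and preserves the normalized hitting number up to a factor of two (Theorem 10). Second, a product construction in one more dimension makes points outside the given set nearly useless (Lemma 11). Together they give $\Omega(\log\log n)$-hardness for hitting rectangles and piercing boxes (Theorem 14), and the tight bound for weak nets (Theorem 15).

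## 2 Preliminaries

A *curve* of complexity $m$ is a sequence of $m$ points in $\mathbb R^d$. As in [CKPR24], $\mathbb X^d_{=m}$ and $\mathbb X^d_m$ denote the curves of complexity exactly $m$ and at most $m$. Logarithms are binary.

**Definition 1 ($p$-DTW).** A *traversal* of $\tau\in\mathbb X^d_{=m}$ and $c\in\mathbb X^d_{=\ell}$ is a sequence $W$ of index pairs from $(1,1)$ to $(m,\ell)$ with steps in $\{(1,0),(0,1),(1,1)\}$. Put
$$\mathrm{cost}_W(\tau,c)=\Big(\sum_{(i,j)\in W}\|\tau_i-c_j\|_2^p\Big)^{1/p},\qquad \mathrm{dtw}_p(\tau,c)=\min_W\mathrm{cost}_W(\tau,c).$$

**Definition 2 ($(\alpha,\beta)$-approximation).** Given $n$ curves $X\subset\mathbb X^d_m$, the cost of $C\subset\mathbb X^d_\ell$ is $\sum_{\tau\in X}\min_{c\in C}\mathrm{dtw}_p(\tau,c)$. Let $\mathrm{OPT}$ be the least cost of $k$ centers. An *$(\alpha,\beta)$-approximation* for $(k,\ell)$-median is a set of at most $\beta k$ centers of cost at most $\alpha\,\mathrm{OPT}$.

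Throughout, $d$, $\ell$, the rational exponent $p\ge1$ and the accuracy of the clustering algorithm are constants, while $k$, $m$ and $n$ belong to the input. Input coordinates are integers. We treat costs as exact, since evaluating them to polynomially many bits only affects the accuracy parameter.

**Definition 3 (set systems).** A *set system* $H=(V,\mathcal E)$ is a finite family of nonempty subsets of $V$. Its *hitting number* $\mathrm{hit}(H)$ is the least size of a subset of $V$ that meets every member. The system is *$\Delta$-bounded* if every member has at most $\Delta$ elements and $\mathcal E$ comes partitioned into $\Delta$ *colors*, each consisting of pairwise disjoint sets.

**Definition 4 (prefix boxes).** Fix an alphabet $\{0,\dots,Q-1\}$ and a length $L$. A *point* is a tuple of strings of length $L$, and a *prefix box* is a tuple of strings of length at most $L$. The point $(z_1,z_2,\dots)$ lies in the box $(u_1,u_2,\dots)$ if each $u_j$ is a prefix of $z_j$. A prefix box with two coordinates is a *prefix rectangle*. The *piercing number* $\mathrm{pierce}(\mathcal B)$ is the least number of points meeting all boxes of $\mathcal B$.

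Prefix boxes can be realized as ordinary boxes.

**Lemma 5.** *Let $B\ge10Q$. For a string $u$, let $\mathrm{val}(u)=\sum_iu_iB^{-i}$, and let $J(u)$ be the closed interval of radius $B^{-|u|}/4$ around $\mathrm{val}(u)$.*

1. *If $u$ is a prefix of $z$, then $0\le\mathrm{val}(z)-\mathrm{val}(u)\le2QB^{-|u|-1}\le B^{-|u|}/5$.*
2. *If neither of $u,u'$ is a prefix of the other, then $J(u)\cap J(u')=\emptyset$.*

*Applying $\mathrm{val}$ to points and $J$ to boxes, coordinate by coordinate, preserves all incidences and the piercing number.*

*Proof.* The first claim follows by summing a geometric series. If $u$ and $u'$ first differ at position $i$, the first claim gives $|\mathrm{val}(u)-\mathrm{val}(u')|\ge\frac45B^{-i}$, whereas the two radii sum to at most $\frac12B^{-i}$. This proves the second claim, and the two together show that incidences are preserved.

Finally, the strings whose intervals contain a given real number are all prefixes of the longest one among them. So any real point can be replaced by a tuple of strings that lies in all the boxes containing it. ∎

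## 3 A bicriteria approximation algorithm for $(k,\ell)$-median

In this section we approximate DTW balls by boxes of few shapes, and then round a linear program.

### 3.1 Approximating DTW balls by boxes

We first show that constantly many traversals serve all centers. The subdivision in the proof resembles the balanced partitions used for segmentation coresets [RVFFR14]. We use the following result of [CKPR24]: given $\tau$, one can compute in polynomial time a curve $\sigma\in\mathbb X^d_\ell$ with $\mathrm{dtw}_p(\tau,\sigma)\le2\,\mathrm{dtw}_p(\tau,c)$ for all $c\in\mathbb X^d_\ell$.

**Lemma 6.** *Let $\varepsilon\in(0,1]$ be fixed. Given $\tau\in\mathbb X^d_m$, one can compute in polynomial time a set $\mathcal W$ of $O(1)$ traversals such that every $c\in\mathbb X^d_\ell$ has some $W\in\mathcal W$ with $\mathrm{cost}_W(\tau,c)\le(1+\varepsilon)\mathrm{dtw}_p(\tau,c)$.*

*Proof.* Compute $\sigma$ as above and put $r_0=\mathrm{dtw}_p(\tau,\sigma)$. Let $\bar\tau_i$ be the first vertex of $\sigma$ matched to $\tau_i$ in an optimal traversal. The indices of $\tau$ split into at most $\ell$ intervals on which $\bar\tau$ is constant, and the *masses* $\|\tau_i-\bar\tau_i\|^p$ sum to at most $r_0^p$.

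Put $\theta=(\varepsilon r_0/4)^p/\ell^2$ and cut each interval into *cells* from left to right. Whenever the next index would raise the mass of the current cell above $\theta$, close that cell and make the index a cell of its own. This happens at most $\ell^2(4/\varepsilon)^p$ times. So there are $O(1)$ cells, and each is a singleton or has mass at most $\theta$.

Call a step of a traversal an *advance at $i$* if it starts from a pair $(i,j)$ and increases $j$. A traversal is determined by the locations and types of its fewer than $\ell$ advances. Let $\mathcal W$ consist of the traversals, for all center complexities up to $\ell$, whose advances all lie within distance $\ell$ of an end of a cell. Then $|\mathcal W|=O(1)$.

Let $W$ be optimal for $\tau$ and $c$. Call a cell *bad* if it contains an advance of $W$ at distance more than $\ell$ from both of its ends. There are at most $\ell$ bad cells, and each has more than $\ell$ indices and mass at most $\theta$. Obtain $\tau'$ by replacing $\tau_i$ with $\bar\tau_i$ in the bad cells. Any traversal uses each index $i$ at most $\ell$ times. By Minkowski's inequality, its costs for $\tau$ and $\tau'$ therefore differ by at most $(\ell^2\theta)^{1/p}=\varepsilon r_0/4$.

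Suppose that $W$ enters a bad cell $[a,b]$ at $(a,j_1)$ and leaves it at $(b,j_2)$. Choose $j^*\in[j_1,j_2]$ so that $c_{j^*}$ is closest to the constant value of $\tau'$ on the cell. Reroute $W$ to move diagonally from $(a,j_1)$ until the second index is $j^*$, stay at $j^*$, and finish diagonally at $(b,j_2)$.

The new part has exactly $b-a+1$ pairs and uses each $j\neq j^*$ in $[j_1,j_2]$ once. The old part had at least that many pairs and used each such $j$ at least once. Hence the cost for $\tau'$ does not increase. After rerouting all bad cells we have a member of $\mathcal W$ whose cost for $\tau$ is at most $\mathrm{dtw}_p(\tau,c)+\varepsilon r_0/2\le(1+\varepsilon)\mathrm{dtw}_p(\tau,c)$. ∎

Let $g\ge1$ be an integer. A *grid cube* of side $s$ is a set $s(z+[0,1)^d)$ with $z\in\mathbb Z^d$. A *$g$-box* is a product of $\ell'\le\ell$ grid cubes whose sides $s_1,\dots,s_{\ell'}$ are integer powers of $2^g$, with all ratios at most $2^gm$. We regard it as a subset of $\mathbb X^d_{=\ell'}$. Its *shape* is $(\ell',s_2/s_1,\dots,s_{\ell'}/s_1)$. Two $g$-boxes of the same shape are nested or disjoint, and the number of shapes is at most
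$$\Sigma=\ell\,\big(3+2(\log m)/g\big)^{\ell-1}.$$

**Lemma 7.** *For $\tau\in\mathbb X^d_m$ and $r>0$, the ball $\{c\in\mathbb X^d_\ell:\mathrm{dtw}_p(\tau,c)\le r\}$ is covered by $O(1)$ $g$-boxes on which $\mathrm{dtw}_p(\tau,\cdot)\le(1+2^{g+1}\varepsilon)r$. The constant is independent of $g$. Given a curve in the ball, a box of the cover containing it can be found in polynomial time.*

*Proof.* For $W\in\mathcal W$, let $K_W=\{c:\mathrm{cost}_W(\tau,c)\le(1+\varepsilon)r\}$. By Lemma 6 these sets cover the ball. Let $w_j\in[1,m]$ count the pairs of $W$ with second index $j$. Put
$$t_j=\frac{\varepsilon r}{\sqrt d\,(\ell w_j)^{1/p}},$$
and let $s_j$ be the power of $2^g$ in $[t_j,2^gt_j)$. Take all $g$-boxes with these sides that meet $K_W$.

For $c,c'\in K_W$, Minkowski's inequality gives $w_j^{1/p}\|c_j-c_j'\|\le4r$. So $\|c_j-c_j'\|=O(s_j)$, and $O(1)$ boxes are taken. Within one box, $\mathrm{cost}_W$ varies by at most $(\sum_jw_j(\sqrt d\,s_j)^p)^{1/p}\le2^g\varepsilon r$. To locate a given curve, try all $W\in\mathcal W$ and round. ∎

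### 3.2 Rounding

**Theorem 8.** *Fix $d,\ell,p$ and $\varepsilon_0>0$. For any $\alpha\ge1+\varepsilon_0$, an $(\alpha,\beta)$-approximation for $(k,\ell)$-median under $\mathrm{dtw}_p$ with $\beta=O(\log(2+\log_\alpha m))$ can be computed in deterministic polynomial time. If $\ell\le2$, one can achieve $\beta=O(1)$.*

*Proof.* Put $g=\lceil\log\alpha\rceil$, and let $\varepsilon$ be a small constant depending on $\varepsilon_0$.

*Candidates.* If $\mathrm{OPT}<1/2$, rounding the center vertices to integer points gives cost zero. This case is recognized and solved by deleting consecutive repeated vertices from every input curve. So assume $\mathrm{OPT}\ge1/2$.

We may assume that the optimal centers lie in the bounding box of the input, of diameter $D$. Let $\rho_0=\varepsilon/(n(m+\ell))$. For each input vertex and each power of two $\rho\in[\rho_0,2D]$, choose $O(1)$ points that approximate the ball of radius $\rho$ around that vertex within distance $\varepsilon\rho$. The *candidates* are the polynomially many curves in $\mathbb X^d_\ell$ on the chosen points.

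A center vertex at distance $\delta$ from its nearest input vertex is within $2\varepsilon(\delta+\rho_0)$ of a chosen point. Hence some $k$ candidates have cost at most $(1+2\varepsilon)\mathrm{OPT}+2\varepsilon^2\le(1+6\varepsilon)\mathrm{OPT}$.

*Filtering.* Following [LV92], solve the following linear program over the candidates:
$$\min\sum_{\tau,c}x_{\tau c}\,\mathrm{dtw}_p(\tau,c)\quad\text{subject to}\quad\sum_cx_{\tau c}=1,\quad0\le x_{\tau c}\le y_c,\quad\sum_cy_c\le k.$$
Put $r_\tau=(1+\varepsilon)\sum_cx_{\tau c}\mathrm{dtw}_p(\tau,c)+\varepsilon/n$. Then $\sum_\tau r_\tau\le(1+O(\varepsilon))\mathrm{OPT}$. By Markov's inequality, the ball of radius $r_\tau$ around $\tau$ has $y$-weight at least $\varepsilon/(1+\varepsilon)$. So one box in its cover from Lemma 7 has weight at least a constant $\kappa>0$. Choose such a box for every $\tau$.

Any set of centers that pierces the chosen boxes has cost at most
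$$(1+2^{g+1}\varepsilon)(1+O(\varepsilon))\,\mathrm{OPT}=(1+O(\alpha\varepsilon))\,\mathrm{OPT}.$$
This is at most $\alpha\,\mathrm{OPT}$ when $\varepsilon$ is small in terms of $\varepsilon_0$.

*Piercing.* It suffices to pierce the distinct inclusion-minimal chosen boxes. Those of one shape are disjoint, so there are at most $\Sigma k/\kappa$ in total. By averaging with respect to $y$, every subfamily has a candidate that lies in at least a $\kappa/k$ fraction of its boxes. After $\lceil(k/\kappa)\ln\Sigma\rceil$ greedy choices at most $k/\kappa$ boxes remain, and we pierce them individually. This uses $O(k\log(2+\log_\alpha m))$ centers.

Now let $\ell\le2$. Minimal boxes with one factor are disjoint. Two distinct minimal boxes $A_1\times A_2$ and $A_1'\times A_2'$ intersect exactly when $A_1\subsetneq A_1'$ and $A_2\supsetneq A_2'$, or vice versa. This relation is a partial order. Every chain has a common point, and every antichain consists of at most $k/\kappa$ disjoint boxes. By Dilworth's theorem, in its algorithmic form via bipartite matching, $O(k)$ centers suffice. ∎

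## 4 Lifting set systems to rectangles

We now simulate an arbitrary $\Delta$-bounded system $H=(V,\mathcal E)$ in the plane. Each element $v$ is replaced by many points. The name of a set containing $v$ is split between one horizontal and one vertical digit of these points, as in additive secret sharing. A rectangle reads both digits at one position and only one digit at every other position.

The difficulty is that the copies of different elements could cooperate to form a small hitting set. We prevent this by permuting the digits at random. Random digit permutations appear in Owen's scrambled nets [Owe95], and exposing random coordinates digit by digit underlies the lower bounds of [CPST09, PT13].

**Construction.** Put
$$q=\max\{|\mathcal E|+1,\,36\Delta^4\},\qquad T=20000\Delta^9,\qquad M=2\Delta T,\qquad\Omega=\mathbb Z_q^M.$$
Give the sets distinct nonzero names $\nu(e)\in\mathbb Z_q$. For a color $c$, let $\nu_c(v)$ be the name of the set of color $c$ containing $v$, or $0$ if there is none.

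Divide the positions $1,\dots,M$ into $T$ *blocks* of $2\Delta$ consecutive positions. In each block, position number $2c-1$ is the *shuffling position* of color $c$, and position number $2c$ is its *testing position*. A *$j$-line* is a set of $q$ elements of $\Omega$ that differ only in coordinate $j$.

For each $v$ and $j$ we define a bijection $\phi_{v,j}$ of $\Omega$ that changes only coordinate $j$. On the $j$-line $\lambda$ it acts by
$$z_j\mapsto\begin{cases}\pi_{v,\lambda}(z_j)&\text{if $j$ is a shuffling position,}\\ \pi_\lambda(z_j)+\nu_c(v)&\text{if $j$ is a testing position of color $c$.}\end{cases}$$
All $\pi_{v,\lambda}$ and $\pi_\lambda$ are independent uniformly random permutations of $\mathbb Z_q$.

Let $P=V\times\Omega$. For $(v,y)\in P$, put $z^0(v,y)=y$ and $z^j(v,y)=\phi_{v,j}(z^{j-1}(v,y))$. Writing $x=z^M(v,y)$, we have
$$z^j(v,y)=(x_1,\dots,x_j,y_{j+1},\dots,y_M).$$
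We place $(v,y)$ at the point $(x_1x_2\cdots x_M,\ y_My_{M-1}\cdots y_1)$. Different members of $P$ may share a location.

For each testing position $j$, each set $e$ of its color and each $z\in\Omega$, the family $\mathcal R$ contains the prefix rectangle
$$R(j,e,z)=\big(z_1\cdots z_{j-1}\,\xi,\ \ z_M\cdots z_j\big),\qquad\xi=\pi_\lambda(z_j)+\nu(e),$$
where $\lambda$ is the $j$-line through $z$. Comparing digits shows that
$$(v,y)\in R(j,e,z)\iff z^{j-1}(v,y)=z\ \text{ and }\ v\in e.\tag{1}$$

**Analysis.** For $S\subseteq P$, let $f_v^j:\Omega\to\{0,1\}$ be the indicator function of $\{z^j(v,y):(v,y)\in S\}$. Write $\langle f\rangle$ for the average of $f$ over $\Omega$, and put $\|f\|=\langle|f|\rangle$. For an interval $I$ of positions, let $A_I$ be the operator that averages over the coordinates in $I$, and abbreviate $A_j=A_{\{j\}}$. These operators commute and do not increase $\|\cdot\|$. Since $\phi_{v,j}$ permutes each $j$-line,
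$$A_If_v^{j-1}=A_If_v^j\qquad\text{for }j\in I.\tag{2}$$

Consider a block $I=[s,t]$, a set $e$ and an element $v\in e$. Let $j\in I$ be the shuffling position of the color of $e$. Define three errors:
$$\begin{aligned}
\mathrm{ind}_e(I)&=\Big\langle\prod_{u\in e}(1-A_jf_u^j)\Big\rangle-\Big\langle\prod_{u\in e}(1-f_u^j)\Big\rangle,\\
\mathrm{left}_{e,v}(I)&=\|A_jf_v^j-A_{[s,j]}f_v^j\|,\\
\mathrm{right}_{e,v}(I)&=\|A_jf_v^j-A_{[j,t]}f_v^j\|.
\end{aligned}$$
The first measures how much better $S$ performs than independent choices with the same densities on $j$-lines. The other two measure how much these densities vary within the block.

**Lemma 9.** *Let $\eta=1/(6\Delta^2)$. With probability at least $0.99$, for all $S\subseteq P$, $e\in\mathcal E$ and $v\in e$, each of the three errors has average at most $\eta$ over the $T$ blocks.*

*Proof.* Fix $e$, $v$ and the initial functions $(f_u^0)_{u\in e}$. Expose the permutations from left to right. When a block $I=[s,t]$ is reached, the functions $f_u^{s-1}$ are determined. We first bound the conditional expectations of $\mathrm{ind}_e(I)$ and $\mathrm{left}_{e,v}(I)$.

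Condition on all positions before $j$. For fixed $z$, the points $\phi_{u,j}^{-1}(z)$ with $u\in e$ are independent and uniform on the $j$-line through $z$. Hence $\prod_u(1-f_u^j(z))$ has expectation $\prod_u(1-A_jf_u^{j-1}(z))$. By (2), $\mathrm{ind}_e(I)$ has conditional expectation zero.

Next, condition only on the positions before $s$. Let $\Phi=\phi_{v,j-1}\circ\dots\circ\phi_{v,s}$, so that $f_v^{j-1}=f_v^{s-1}\circ\Phi^{-1}$. For the single element $v$, the permutations applied on all lines are independent and uniform, also at testing positions. Thus $\Phi^{-1}(z)$ is uniform among the points that agree with $z$ outside $[s,j-1]$.

The $q$ points of a $j$-line have independent preimages. Indeed, $\Phi$ preserves coordinate $j$, so their trajectories use disjoint collections of lines. It follows that $A_jf_v^{j-1}(z)$ is an average of $q$ independent indicators and has mean $A_{[s,j]}f_v^{s-1}(z)$. By (2), $\mathrm{left}_{e,v}(I)$ has conditional expectation at most $1/(2\sqrt q)\le\eta/2$.

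Let $Y_I$ be either of these two errors. Given the earlier blocks, $Y_I$ depends on permutations with at most $2\Delta^2q^M$ values in total. Composing one of these permutations with a transposition changes each $f_u^j$ in at most two points, so it changes $Y_I$ by at most $4\Delta q^{-M}$. Exposing the values one at a time therefore gives a martingale from $\mathbb E[Y_I\mid\text{earlier blocks}]$ to $Y_I$ with increments bounded by $4\Delta q^{-M}$. Concatenating the increments of all blocks and applying Azuma's inequality yields
$$\Pr\Big[\sum_IY_I>\eta T\Big]\le\exp\Big(-\frac{(\eta T/2)^2}{2\cdot2\Delta^2q^MT\cdot16\Delta^2q^{-2M}}\Big)=\exp\Big(-\frac{Tq^M}{9216\Delta^8}\Big)\le\exp(-2\Delta q^M).$$

For $\mathrm{right}_{e,v}$, fix the final function $f_v^M$ instead and expose the blocks from right to left. The inverses of the permutations applied to $v$ are again independent and uniform. So the argument for $\mathrm{left}_{e,v}$ gives the same bound.

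There are at most $2^{\Delta q^M}$ choices for the fixed functions, and they account for every $S$, even one chosen after the permutations. A union bound gives failure probability at most $|\mathcal E|(2\Delta+1)2^{\Delta q^M}\exp(-2\Delta q^M)<0.01$. ∎

**Theorem 10.** *The system $(P,\mathcal R)$ constructed from a $\Delta$-bounded system $H$ has the following properties.*

1. *The rectangle $R(j,e,z)$ contains exactly $|e|$ members of $P$. Every point, whether in $P$ or not, lies in at most $M$ rectangles.*
2. *If $U$ is a hitting set of $H$, then $U\times\Omega$ is a hitting set of $(P,\mathcal R)$.*
3. *With probability at least $0.99$, we have $\mathrm{hit}(P,\mathcal R)\ge\frac12q^M\,\mathrm{hit}(H)$.*

*Proof.* For each $v$, the map $y\mapsto z^{j-1}(v,y)$ is a bijection. With (1), this gives the count in the first claim and the second claim. For fixed $j$, the rectangles are distinct and have the same prefix lengths, so they are disjoint. This completes the first claim.

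Assume the conclusion of Lemma 9, and let $S$ be a hitting set. For a block $I=[s,t]$, put $h_{v,I}=A_If_v^j$. By (2) this is the same function for all $j\in I$, and $\sum_v\langle h_{v,I}\rangle=|S|/q^M$.

Fix $e$ and its shuffling position $j\in I$. Since $S$ hits every $R(j+1,e,z)$, equation (1) shows that $\prod_{v\in e}(1-f_v^j)$ vanishes identically. Moreover,
$$A_j-A_I=(A_j-A_{[s,j]})+A_{[s,j]}(A_j-A_{[j,t]}),$$
so $\|A_jf_v^j-h_{v,I}\|\le\mathrm{left}_{e,v}(I)+\mathrm{right}_{e,v}(I)$. A product of numbers in $[0,1]$ is $1$-Lipschitz in each factor. Hence
$$\Big\langle\prod_{v\in e}(1-h_{v,I})\Big\rangle\le\mathrm{ind}_e(I)+\sum_{v\in e}\big(\mathrm{left}_{e,v}(I)+\mathrm{right}_{e,v}(I)\big).$$
The right side has average at most $(2\Delta+1)\eta\le1/(2\Delta)$ over the blocks.

On the other hand, every $h\in[0,1]^V$ satisfies
$$\sum_{v\in V}h_v+\sum_{e\in\mathcal E}\prod_{v\in e}(1-h_v)\ge\mathrm{hit}(H).$$
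To see this, select each $v$ independently with probability $h_v$, and add one element from every set that was missed. Apply this inequality to $h_v=h_{v,I}(z)$ and average over $z$ and $I$. We obtain
$$\frac{|S|}{q^M}+\frac{|\mathcal E|}{2\Delta}\ge\mathrm{hit}(H).$$
The sets of one color are disjoint, so $|\mathcal E|\le\Delta\,\mathrm{hit}(H)$. The third claim follows. ∎

## 5 Lower bounds for hitting and piercing boxes

### 5.1 From hitting to piercing

Center curves can be placed anywhere, so we must handle points outside $P$. As the end of the proof of Theorem 8 suggests, prefix rectangles are easy to pierce. A third coordinate changes this.

**Lemma 11.** *Let $P$ be a finite multiset of pairs of strings of length $M$. Let $\mathcal R$ be a family of prefix rectangles, each containing a member of $P$, such that no point lies in more than $M$ rectangles. One can construct a family $\mathcal B$ of $M|P|^{M-1}|\mathcal R|$ three-dimensional prefix boxes, with $L=M(M+1)$, that has the following properties.*

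1. *There is a set of $|P|^M$ distinct points such that each box contains as many of them as some rectangle contains members of $P$.*
2. *If $P$ can be partitioned into $b$ hitting sets, then $\mathrm{pierce}(\mathcal B)\le|P|^M/b$.*
3. *$\mathrm{pierce}(\mathcal B)\ge\frac12|P|^{M-1}\,\mathrm{hit}(P,\mathcal R)$.*

*Proof.* Enlarge the alphabet so that each $a\in P$ has its own symbol $[a]$. Let $\hat x(a)$ and $\hat y(a)$ be the two coordinates of $a$, each followed by $[a]$. Choose a *level* $t\in\{1,\dots,M\}$, a *context* $(a_i)_{i\ne t}\in P^{M-1}$ and a rectangle $R=(u,u')$. For each such choice, create the box
$$\Big(\hat x(a_1)\cdots\hat x(a_{t-1})\,u,\quad\hat y(a_1)\cdots\hat y(a_{t-1})\,u',\quad[a_M]\cdots[a_{t+1}]\Big).$$
Represent a tuple $(a_1,\dots,a_M)\in P^M$ by the point
$$\big(\hat x(a_1)\cdots\hat x(a_M),\ \ \hat y(a_1)\cdots\hat y(a_M),\ \ [a_M]\cdots[a_1]\,0\cdots0\big).$$
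This point lies in a box exactly when the tuple agrees with the context of the box and $a_t\in R$. This proves the first claim.

For the second, let $\chi:P\to\mathbb Z_b$ describe the partition. Classify the tuples by the value of $\sum_i\chi(a_i)$. Within one class, fixing a context lets $a_t$ range over an entire hitting set. So every class pierces $\mathcal B$, and the smallest class has at most $|P|^M/b$ members.

For the third, let $Z$ pierce $\mathcal B$. Cut the first two coordinates of each $\zeta\in Z$ into $M$ words of length $M+1$. Say that $\zeta$ is *honest* at level $t$ if its two $t$-th words are $\hat x(a)$ and $\hat y(a)$ for the same $a\in P$. If $\zeta$ lies in a box of level $t$, then it is honest at all earlier levels, and it determines the context of that box.

For each level $t$ and each context, we build a hitting set of $(P,\mathcal R)$ from the points of $Z$ that lie in boxes with this level and context. A point that is honest at level $t$ contributes the corresponding $a$. Any other point meets at most $M$ of these boxes, and contributes one member of $P$ from each corresponding rectangle.

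A given $\zeta$ contributes at most one element at each honest level, at most $M$ elements at its first dishonest level, and nothing at later levels. Summing over all levels and contexts gives $2M|Z|\ge M|P|^{M-1}\mathrm{hit}(P,\mathcal R)$. ∎

### 5.2 Hardness of approximation and weak nets

For some constant $\gamma>0$, it is NP-hard to distinguish $3$-colorable $5$-regular graphs from $5$-regular graphs in which every $3$-coloring leaves at least a $\gamma$ fraction of the edges monochromatic [FHKS02]. Call these *yes-graphs* and *no-graphs*, and let $N$ be the number of vertices. The next proposition combines known reductions. We prove it in Appendix A.

**Proposition 12.** *Given such a graph and an integer $\beta\ge1$, one can compute in time $N^{2^{O(\beta)}}$ a $2^{O(\beta)}$-bounded system $H=(V,\mathcal E)$ and an integer $k_0$ with the following properties. For a yes-graph, $V$ can be partitioned into hitting sets of size $k_0$. For a no-graph, $\mathrm{hit}(H)>4\beta k_0$.*

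**Corollary 13.** *Given such a graph and an integer $\beta\ge1$, a randomized algorithm computes in time $N^{2^{O(\beta)}}$ an integer $k$ and a family $\mathcal B$ of three-dimensional prefix boxes, with $L=2^{O(\beta)}$ and $Q\le N^{2^{O(\beta)}}$. For a yes-graph, $\mathrm{pierce}(\mathcal B)\le k$. For a no-graph, $\mathrm{pierce}(\mathcal B)>\beta k$ with probability at least $0.99$.*

*Proof.* Apply Proposition 12, Theorem 10 and Lemma 11 in turn, and put $k=k_0q^M|P|^{M-1}$. Since $M=O(\Delta^{10})=2^{O(\beta)}$, all objects have size $N^{2^{O(\beta)}}$.

For a yes-graph, $P$ is partitioned into $|V|/k_0$ hitting sets, so $\mathrm{pierce}(\mathcal B)\le|P|^Mk_0/|V|=k$. For a no-graph, with probability at least $0.99$,
$$\mathrm{pierce}(\mathcal B)\ge\tfrac14|P|^{M-1}q^M\,\mathrm{hit}(H)>\beta k.\qquad∎$$

Write $\mathrm{BPQP}$ for the class of problems solvable in bounded-error randomized time $2^{(\log N)^{O(1)}}$.

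**Theorem 14.** *Consider either the problem of hitting axis-parallel rectangles in $\mathbb R^2$ or that of piercing axis-parallel boxes in $\mathbb R^3$, on instances with $n$ objects. Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no randomized polynomial-time algorithm achieves a constant approximation ratio. There is a constant $c>0$ such that, unless $\mathrm{NP}\subseteq\mathrm{BPQP}$, none achieves ratio $c\log\log n$.*

*Proof.* Corollary 13 gives a gap of $\beta$ for piercing. The intermediate system $(P,\mathcal R)$ gives a gap of $2\beta$ for hitting. Lemma 5 makes both instances geometric.

For constant $\beta$, the reductions take polynomial time. For $\beta=\lceil\log\log N\rceil$, they take quasi-polynomial time, and $\log\log n=O(\beta)$. ∎

A *weak $\varepsilon$-net* of a finite point set is a set of arbitrary points that meets every axis-parallel box containing at least an $\varepsilon$ fraction of the point set. The following bound is unconditional. It matches the upper bounds of [AES10, Ezr10] in every fixed dimension at least three.

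**Theorem 15.** *For every sufficiently small $\varepsilon>0$, there is a finite set in $\mathbb R^3$ all of whose weak $\varepsilon$-nets have size $\Omega(\frac1\varepsilon\log\log\frac1\varepsilon)$.*

*Proof.* Let $H$ consist of all $s$-element subsets of a set of size $2s$. It is $4^s$-bounded, and $\mathrm{hit}(H)=s+1$. Apply Theorem 10, Lemma 11 and Lemma 5. We get $|P|^M$ points, where $|P|=2sq^M$, and boxes that each contain a fraction $\varepsilon_s=s/|P|^M$ of them. Piercing these boxes requires at least $\frac14|P|^{M-1}q^Ms=s/(8\varepsilon_s)$ points. Also, $\log\log(1/\varepsilon_s)\le Cs$ for an absolute constant $C$.

Given $\varepsilon$, let $s=\lfloor\frac1C\log\log\frac1\varepsilon\rfloor$, so that $\varepsilon_s\ge\varepsilon$. Take $\lfloor\varepsilon_s/\varepsilon\rfloor$ far-apart translates of the construction. Every box contains at least an $\varepsilon$ fraction of their union, and piercing all boxes takes at least $s/(16\varepsilon)$ points. ∎

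## 6 Application to DTW clustering

We return to time series. A long run of equal values forces the matched center vertex into a short interval, so three runs describe a box.

**Theorem 16.** *Fix $d\ge1$, $\ell\ge3$ and $p\ge1$. There is a constant $C$ such that $(k,\ell)$-median under $\mathrm{dtw}_p$ has*

1. *no randomized polynomial-time $\big(m^{2^{-C\beta}},\beta\big)$-approximation for any constant $\beta\ge1$, unless $\mathrm{NP}\subseteq\mathrm{BPP}$;*
2. *no randomized polynomial-time $\big(2^{\sqrt{\log m}},\frac1C\log\log m\big)$-approximation for all large $m$, unless $\mathrm{NP}\subseteq\mathrm{BPQP}$.*

*Proof.* We may assume that $\beta$ is an integer. We may also assume $d=1$, since projecting the centers onto a line that contains the input does not increase any cost.

Take $\mathcal B$ and $k$ from Corollary 13, put $n=|\mathcal B|$, and use Lemma 5 with
$$B=\big\lceil\max\{(50nQ)^2,\ 2^{8pL},\ \ell+6\}\big\rceil.$$
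For a box $(u_1,u_2,u_3)$, let $u_4,\dots,u_\ell$ be empty strings. Create a curve consisting of $\ell$ runs, where run $j$ repeats the value $2j+\mathrm{val}(u_j)$ exactly $w_j=\lceil B^{p|u_j|}\rceil$ times. These curves have complexity $m\le6B^{pL}+\ell\le B^{2pL}$, so the instance has size $N^{2^{O(\beta)}}$. Scaling by $B^L$ makes the coordinates integral. We state all costs before scaling.

Suppose that $k$ points pierce $\mathcal B$. Turn each point $(z_1,z_2,z_3)$ into the center with vertices $2j+\mathrm{val}(z_j)$, where $z_4,\dots,z_\ell$ are empty. If the point lies in a box, match run $j$ of the corresponding curve to vertex $j$. By Lemma 5, this costs at most
$$\sum_{j=1}^3w_j^{1/p}\cdot2QB^{-|u_j|-1}\le12Q/B.$$
Hence $\sqrt B\cdot\mathrm{OPT}\le12nQ/\sqrt B\le0.24$.

Conversely, suppose that a center $c\in\mathbb X^1_\ell$ has distance less than $1/4$ from the curve of a box. Different runs are more than $1$ apart, so no vertex of $c$ is matched to two runs. Therefore $c$ has exactly $\ell$ vertices, and $c_j$ is matched to all of run $j$. This gives
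$$|c_j-2j-\mathrm{val}(u_j)|<\tfrac14w_j^{-1/p}\le\tfrac14B^{-|u_j|}.$$
Thus $(c_1-2,c_2-4,c_3-6)$ lies in $J(u_1)\times J(u_2)\times J(u_3)$. By Lemma 5, every solution of total cost below $1/4$ has at least $\mathrm{pierce}(\mathcal B)$ centers.

Consequently, a $(\sqrt B,\beta)$-approximation distinguishes yes-graphs from no-graphs. The first claim follows from $m^{1/(4pL)}\le\sqrt B$ and $L=2^{O(\beta)}$.

For the second claim, take $\beta=\lceil\log\log N\rceil$. The reduction is then quasi-polynomial, and $\log\log m=O(\beta)$. Since $\log B\ge8pL$, we also have $\sqrt{\log m}\le\sqrt{2pL\log B}\le\frac12\log B$, as required. ∎

## 7 Conclusion

For centers of fixed complexity, the polynomial loss in DTW clustering disappears once the number of centers grows by a factor of order $\log\log m$. From $\ell=3$ on, and under the stated complexity assumption, no asymptotically smaller factor suffices. The double logarithm is the one familiar from $\varepsilon$-nets for boxes, and our reductions show that it limits all efficient algorithms.

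Our algorithm has not been optimized for speed, and its constants are exponential in $d\ell$. It would be useful to have a version that runs in near-linear time, and to derandomize the reductions. Theorems 14 and 15 also leave open the case of piercing and weak nets for rectangles in the plane. Prefix rectangles cannot settle it, since Dilworth's theorem pierces them optimally.

## A Hard bounded set systems

We use the reduction of Lund and Yannakakis [LY94] in the bounded-degree regime studied by Trevisan [Tre01]. The idea of starting from $3$-colorings to obtain many disjoint solutions is from [FHKS02].

*Proof of Proposition 12.* Consider the following game on the given graph. One player receives a random edge and answers with one of its six proper colorings. The other receives a random endpoint of that edge and answers with a color. They win if their answers agree at that endpoint.

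For a no-graph, the winning probability is at most $1-\gamma/2$. By the parallel repetition theorem [Raz98], the probability of winning $r$ independent copies played simultaneously is then at most $2^{-cr}$, for a constant $c>0$. Put $t=32\beta$ and choose $r=O(\log t)$ with $2^{-cr}<3/(4t^2)$.

Let $V$ consist of the pairs $(u,a)$, where $u$ is an $r$-tuple of edges and $a$ is one of the $6^r$ answers to $u$. Let $k_0$ be the number of tuples $u$. Call $u$ a *neighbor* of an $r$-tuple $w$ of vertices if $w_i\in u_i$ for all $i$. In that case, let $a|_w\in\{1,2,3\}^r$ denote the colors that $a$ gives to $w$.

Choose a family $\mathcal Z$ of subsets of $\{1,2,3\}^r$ with the following property: for any two disjoint sets $F,F'$ of size at most $t$, some $Z\in\mathcal Z$ avoids $F$ and contains $F'$. There are at most $(3^r+1)^{2t}$ such pairs, and a random $Z$ serves each with probability at least $4^{-t}$. Greedy selection with exhaustive search therefore finds such a family of size $O(4^ttr)$ within the stated time.

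For each $w$, each ordered pair $u,u'$ of its neighbors (possibly equal), and each $Z\in\mathcal Z$, put into $\mathcal E$ the nonempty set
$$\{(u,a):a|_w\in Z\}\ \cup\ \{(u',a'):a'|_w\notin Z\}.$$
Each set has at most $2\cdot6^r$ elements, and each element lies in at most $2\cdot10^r|\mathcal Z|$ sets. Coloring the sets greedily shows that $H$ is $2^{O(\beta)}$-bounded.

For a yes-graph, fix a proper coloring and apply a permutation of the three colors in each of the $r$ copies. This selects one answer for each $u$, and the selected answers agree at every $w$. So they form a hitting set of size $k_0$. The six permutations act simply transitively on the proper colorings of an edge. Hence the $6^r$ hitting sets obtained in this way partition $V$.

Now let $S$ be a hitting set with $|S|\le4\beta k_0$, and put $S_u=\{a:(u,a)\in S\}$. At most an eighth of these lists have more than $t$ members. Choose $w$ uniformly, together with two independent random neighbors $u,u'$. By regularity, each of $u,u'$ is uniform. So with probability at least $3/4$, both lists have size at most $t$. In that event their restrictions to $w$ intersect, since otherwise some $Z\in\mathcal Z$ would give a set that $S$ misses.

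Let the first player answer $u$ with a random member of $S_u$. Let the second answer $w$ by choosing a random neighbor $u'$ and restricting a random member of $S_{u'}$. When a list is empty, the answer is arbitrary. The players win with probability at least $3/(4t^2)>2^{-cr}$, so the graph is not a no-graph. ∎
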